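\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\oper\,}
\renewcommand{\spt}{\operatorname{spt}}

\title{Regularity of optimal transport between convex hypersurfaces:\\
degenerate pairs and the splitting of mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study optimal transport, for the squared Euclidean distance, between the
boundaries of two uniformly convex bodies. Gangbo and McCann showed that mass
may split along two branches, one of which is a homeomorphism. We determine the
optimal regularity of this homeomorphism, following the scheme used by Loeper on
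the sphere. For continuous positive densities we prove that the optimal plan
stays away from the set where the cost degenerates. For smooth hypersurfaces and
H\"older densities we deduce that both branches are bi-Lipschitz. An example with
smooth densities on round spheres shows that the homeomorphism need not be $C^1$.
\end{abstract}

\section{Introduction}

\subsection{The Monge--Kantorovich problem between two hypersurfaces}

Let $\Omega,\Lambda\subset\R^{n+1}$, $n\ge1$, be bounded convex domains.
Throughout the paper their boundaries $X,Y$ are of class $C^2$ with positive
Gauss curvature, and $N_X,N_Y$ are the outer unit normals. Given probability
measures $\mu=f\,\Hn$ on $X$ and $\nu=g\,\Hn$ on $Y$, one minimizes
\[
\int_{X\times Y}|x-y|^2\,d\gamma
\]
among the measures $\gamma$ with marginals $\mu$ and $\nu$. An equivalent cost is
$c(x,y)=-x\cdot y$. Kantorovich duality provides potentials
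\[
u(x)=\max_{y\in Y}\{x\cdot y-v(y)\},\qquad v(y)=\max_{x\in X}\{x\cdot y-u(x)\},
\]
such that the minimizer $\gamma$ is concentrated on the compact contact set
\[
\Gamma=\{(x,y)\in X\times Y:\ u(x)+v(y)=x\cdot y\}.
\]
If $(x,y)\in\Gamma$, we call $x$ and $y$ \emph{partners}. Every point has a partner.

The usual theory does not apply, because the cost is not twisted. The gradient of
$x\cdot y$ along $X$ is $P_xy$, the projection of $y$ on $N_X(x)^\perp$. It
determines only a line, and this line usually meets $Y$ twice. The two
intersection points are distinguished by the sign of
\[
\lambda(x,y)=N_X(x)\cdot N_Y(y).
\]
They merge when $\lambda=0$, which is also exactly when $D^2_{xy}c$ is singular.
We call such pairs \emph{degenerate}.

\paragraph{Earlier work}
The problem was studied by Gangbo and McCann \cite{GM}, with a view to shape
recognition. They proved that $\gamma$ is unique, and that in general it is not
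induced by a map. For densities bounded away from zero and infinity, it lies on
the graphs of an \emph{outer} homeomorphism $T:X\to Y$ and of a continuous
\emph{inner} map $T^-$ defined on part of $X$.

When $X$ and $Y$ are round spheres, McCann and Sosio \cite{MS} obtained local
H\"older continuity, with exponent $1/(4n-1)$, away from the degenerate pairs.
Two other results concern regimes where mass does not split. Kitagawa and Warren
\cite{KW} gave smallness conditions under which the plan on the sphere is induced
by a diffeomorphism. Jeong and Kitagawa \cite{JK} proved that it is induced by a
continuous map when $X=Y$ bounds a $C^1$ convex body and $\mu$ is close to $\nu$,
and by a H\"older map if the body is $C^{1,\alpha}$. The recent H\"older estimates
on Riemannian manifolds \cite{OA} concern the intrinsic distance, for which mass
never splits.

As far as we know, two questions have remained open, even for round spheres.
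What happens at the degenerate pairs? How regular are $T$ and $T^-$ when the data
are smooth and mass does split? We answer both.

\paragraph{Organization of the paper}
The results are stated in Section 2. Section 3 computes the curvature of the cost
and recalls the local theory that we need. Each of the last four sections proves
one theorem.

\section{Results}

Our guide is Loeper's treatment of the sphere \cite{L2}. He keeps the optimal map
away from the singular set of the cost by comparing masses, as in \cite{DL}. He
then uses the positivity of the cost-sectional curvature, first to control the
contact set globally and then to apply local estimates. Here the degenerate pairs
take the place of the cut locus.

Two new difficulties arise. First, a single comparison of masses does not exclude
the degenerate pairs, and we need one at every scale. Second, the
Monge--Amp\`ere equation fails wherever mass splits. It turns out that the
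presence of a second branch itself forces a Lipschitz bound at those points.

\subsection{Bounded and continuous densities}

Set $\Gamma^+=\Gamma\cap\{\lambda\ge0\}$ and $\Gamma^-=\Gamma\cap\{\lambda<0\}$.
The first point below is due to Gangbo and McCann. It is a by-product of our
proof of the second.

\begin{theo}\label{holder}
Let $f,g$ be bounded away from zero and infinity.
\begin{enumerate}
\item $\Gamma^+$ is the graph of a homeomorphism $T:X\to Y$, and
$\Gamma^+\subset\spt\gamma$. The set $\Gamma^-$ is the graph of a bijection
$T^-:X_2\to Y_2$ between subsets of $X$ and $Y$. For $x\in X_2$, the vector
$T(x)-T^-(x)$ is a positive multiple of $N_X(x)$, and $T(x)\notin Y_2$.
\item Let $m\ge0$, and let $(x_0,y_0),(x_1,y_1)\in\Gamma$ both satisfy
$\lambda\ge m$, or both satisfy $\lambda\le-m$. Then
\begin{equation}\label{eq:holder}
|y_1-y_0|^{2n-1}\big(|y_1-y_0|+m\big)\le C|x_1-x_0|,
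\end{equation}
where $C$ depends only on $X$, $Y$ and the bounds on $f,g$. In particular, $T$,
$T^-$ and their inverses are globally H\"older continuous with exponent $1/(2n)$.
\end{enumerate}
\end{theo}

The central result is that degenerate pairs do not occur for continuous densities.

\begin{theo}\label{away}
Let $f,g$ be continuous and positive. Then
\[
|N_X(x)\cdot N_Y(y)|\ge\lambda_0>0\qquad\text{for all }(x,y)\in\Gamma.
\]
The constant $\lambda_0$ depends only on $X$, $Y$, and the bounds and moduli of
continuity of $f,g$. In particular, $\Gamma^+$ and $\Gamma^-$ are disjoint compact sets.
\end{theo}

\subsection{Smooth data}

Let $\Sigma$ be the set of $x\in X$ such that $x$ is the first component, or $T(x)$
the second component, of a pair in $\Gamma^-\cap\spt\gamma$. For continuous
positive densities, $\Sigma$ is a compact subset of $X_2\cup T^{-1}(Y_2)$.

\begin{theo}\label{lip}
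Let $X,Y$ be $C^\infty$, and let $f,g\in C^{0,\alpha}$ be positive, with $0<\alpha<1$. Then:
\begin{enumerate}
\item $T:X\to Y$ and $T^-:X_2\to Y_2$ are bi-Lipschitz, $u\in C^{1,1}(X)$ and
$v\in C^{1,1}(Y)$.
\item $T$ is a $C^{1,\alpha}_{\rm loc}$ diffeomorphism of $X\setminus\Sigma$ onto its
image. It is $C^\infty$ there if $f,g$ are $C^\infty$.
\item $\Sigma$ is empty if and only if $\gamma$ is induced by a map.
\end{enumerate}
\end{theo}

Thus, whenever the optimal plan between smooth positive densities is induced by a
map, that map is a smooth diffeomorphism, with no smallness assumption. In general,
the regularity of $T$ in the first point cannot be improved.

\begin{theo}\label{sharp}
For every $n\ge1$ there are positive $C^\infty$ densities on $X=Y=\mathbb S^n$ for
which $T$ is not $C^1$.
\end{theo}

We do not study the shape of $\partial\Sigma$, nor higher regularity inside $\Sigma$.

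\section{Cost-sectional curvature and local regularity}

We use the conditions of Ma, Trudinger and Wang \cite{MTW}, in the notation of \cite{L2}:
\begin{itemize}
\item[\bf A1] The maps $y\mapsto D_xc(x,y)$ and $x\mapsto D_yc(x,y)$ are injective.
\item[\bf A2] The matrix $D^2_{xy}c$ is invertible.
\item[\bf As] With $y$ parametrized by $p=-D_xc(x,y)$, the cost-sectional curvature
$D^2_{p_\eta p_\eta}\big(-D^2_{x_\xi x_\xi}c\big)$ is uniformly positive for unit
vectors $\xi\perp\eta$.
\end{itemize}
A set is $c$-convex with respect to $x$ if its image under $D_xc(x,\cdot)$ is
convex. The following computation is known \cite{MTW,MS}.

\begin{prop}\label{curv}
If $X,Y$ are smooth, then {\bf A1}, {\bf A2} and {\bf As} hold near every pair with
$\lambda>0$.
\end{prop}

\begin{proof}
Write $X$ as a graph over its tangent plane at $x$. Then $p=P_xy$ and
$-D^2_{xx}c=-(y\cdot N_X(x))\,\mathrm{II}_x$, where $\mathrm{II}_x>0$ is the second
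fundamental form. The part of $Y$ where $\lambda(x,\cdot)>0$ is a graph
$y\cdot N_X(x)=\varrho(p)$ with $D^2\varrho<0$. Together with the symmetric
statement, this gives {\bf A1} and {\bf A2}. The curvature equals
$-D^2\varrho(\eta,\eta)\,\mathrm{II}_x(\xi,\xi)>0$.
\end{proof}

The next three results are used only in Section 6. Balls centred at the origin
of $\R^n$ are denoted by $B_r$.

\begin{theo}[\cite{MTW,TW,LTW}]\label{local}
Let $O,O'\subset\R^n$ be bounded domains. Let $c$ be smooth and satisfy {\bf A1},
{\bf A2}, {\bf As} near $\overline O\times\overline{O'}$, and let $O'$ be $c$-convex
with respect to each point of $O$. For $C^{0,\alpha}$ densities on $O,O'$ that are
bounded away from zero, the optimal potential is $C^{2,\alpha}_{\rm loc}$ in $O$.
It is $C^\infty$ if the densities are.
\end{theo}

\begin{theo}[\cite{Ca1,Ca2,Ca3}]\label{caff}
Let $U$ be a convex function on $\R^n$ with superlinear growth, whose
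Monge--Amp\`ere measure lies between two positive multiples of Lebesgue measure.
Then $U$ is strictly convex and $C^1$. It is smooth on every open set where this
measure has constant density.
\end{theo}

\begin{theo}[\cite{DF,OPR}]\label{epsreg}
There is $\eps_0=\eps_0(n,\alpha)>0$ with the following property. Let $c$ be smooth
on $\overline B_3\times\overline B_3$. Let $T:B_2\to B_3$ be a homeomorphism onto its
image, optimal for $c$ between a density $f$ on $B_2$ and a density $g$ on $T(B_2)$. If
\[
\|c+z\cdot w\|_{C^{2,\alpha}}+\|f-1\|_{C^{0,\alpha}}+\|g-1\|_{C^{0,\alpha}}
+\|T-\mathrm{id}\|_{L^\infty}\le\eps_0,
\]
then $|DT|\le1/\eps_0$ on $B_{\eps_0}$.
\end{theo}

This is the $\eps$-regularity theorem of \cite[Theorem 5.3]{DF}, with the estimate
of \cite[Theorem 1.1]{OPR}. In \cite{OPR} the smallness threshold depends on the
cost through an initial bound on the displacement. Here that bound is part of the
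hypothesis.

\section{The contact set: Proof of Theorem \ref{holder}}

The letter $C$ denotes constants depending on $X$, $Y$ and the bounds on $f,g$.
Uniform convexity gives
\begin{equation}\label{conv}
C^{-1}|x-x'|^2\le N_X(x)\cdot(x-x')\le C|x-x'|^2\qquad(x,x'\in X),
\end{equation}
and likewise on $Y$. Recall that $(x,y)\in\Gamma$ exactly when $x$ minimizes
$u(x')-x'\cdot y$ over $x'\in X$. Hence (\ref{conv}) immediately gives:

\begin{lemma}\label{push}
If $(x,y)\in\Gamma$ and $y'=y+\tau N_X(x)\in Y$ with $\tau>0$, then $x$ is a partner
of $y'$, and it is the only one.
\end{lemma}

Given $(x_0,y_0),(x_1,y_1)\in\Gamma$, we write
\[
N=N_X(x_0),\quad P=P_{x_0},\quad p=y_1-y_0,\quad \ell=|p|,\quad k=|Pp|,\quad d=|x_1-x_0|.
\]
The next proposition is Loeper's tube argument \cite{L1}, in the sharp form due to
Liu \cite{Liu}. We carry it out in the ambient space, where the sign of $\lambda$
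plays no role.

\begin{prop}\label{tube}
For any two pairs in $\Gamma$, we have $k\,\ell^{2n-2}\le Cd$.
\end{prop}

\begin{proof}
We prove the inequality with $d$ replaced by any positive number
$d\ge|x_1-x_0|$. We may assume $k\ge Kd$, where $K$ is a large constant to be chosen.
Then (\ref{conv}) gives $p\cdot(x_1-x_0)\le kd+C\ell d^2\le Ckd$.

For $x\in X$ put $z=x-x_0$. The two supporting functions of $u$ give
\[
u(x)-u(x_0)-y_0\cdot z\ge\max\{0,\ p\cdot z-p\cdot(x_1-x_0)\}.
\]
Hence, for $y_t=y_0+tp$ with $t\in[\frac13,\frac23]$,
\begin{equation}\label{double}
u(x)-u(x_0)-y_t\cdot z\ge\tfrac13|p\cdot z|-Ckd.
\end{equation}
For every $y\in Y$, (\ref{conv}) gives $N_Y(y)\cdot(y-y_t)\ge\ell^2/C$. So
$\overline\Lambda$ contains the ball of radius $\ell^2/C$ about $y_t$.

Let $r=\sqrt{kd}/\ell$, so that $r\le K^{-1/2}$. Let $q$ be orthogonal to $N$ and
$Pp$, with $|q|\le\ell^2r$. If $K$ is large, the ray from $y_t+q$ in the direction
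$N$ leaves $\overline\Lambda$ at a point
\[
y=y_t+q+\tau N\in Y,\qquad\tau\ge\ell^2/C.
\]
Let $Z$ be the set of all these points. Its projection $PZ$ is a cylinder of length
$k/3$ and radius $\ell^2r$. Therefore $\nu(Z)\ge k(\ell^2r)^{n-1}/C$.

Let $x$ be any partner of a point $y\in Z$. Then $u(x)-u(x_0)-y\cdot z\le0$, and
(\ref{double}) and (\ref{conv}) yield
\[
\tfrac13|p\cdot z|+C^{-1}\ell^2|z|^2\le C\ell^2r^2+\ell^2r|z|.
\]
Thus $|z|\le Cr$ and $|p\cdot z|\le Ckd$. For $K$ large, the region $|z|\le Cr$ of
$X$ is a graph over $N^\perp$ with slope at most $Cr$. In these coordinates, the
derivative of $p\cdot z$ in the direction $Pp/k$ is at least
\[
k-C\ell r=k-C\sqrt{kd}\ge k/2.
\]
By Fubini's theorem, the partners of points of $Z$ form a set of $\mu$-measure at
most $Cr^{n-1}d$. As $\gamma$ is concentrated on $\Gamma$, this measure is at least
$\nu(Z)$. The proposition follows.
\end{proof}

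\begin{lemma}\label{trans}
If both pairs satisfy $\lambda\ge m$, or both satisfy $\lambda\le-m$, then
$\ell(\ell+m)\le C(k+d)$.
\end{lemma}

\begin{proof}
Write $p=Pp+\sigma N$. By (\ref{conv}) and the Lipschitz continuity of $N_X$,
\begin{align*}
\ell^2/C&\le-p\cdot N_Y(y_0)\le k-\sigma\lambda(x_0,y_0),\\
\ell^2/C&\le p\cdot N_Y(y_1)\le k+\sigma\lambda(x_1,y_1)+Cd.
\end{align*}
One of the two terms containing $\sigma$ is at most $-m|\sigma|$. Since
$|\sigma|\ge\ell-k$ and $m\le1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Proposition \ref{tube} and Lemma \ref{trans} give (\ref{eq:holder}). Taking $d=0$ in
Proposition \ref{tube} shows that the partners of $x$ lie on one line parallel to
$N_X(x)$. Either this line is tangent to $Y$, at a point where $\lambda=0$, or it
enters $\Lambda$ where $\lambda<0$ and leaves where $\lambda>0$. In the second case
the exit point is a partner, by Lemma \ref{push}.

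So $x$ has exactly one partner with $\lambda\ge0$ and at most one with $\lambda<0$.
The same holds with $X$ and $Y$ exchanged. Hence $T$ and $T^-$ are bijections, and
$T$ is a homeomorphism because its graph is compact.

By Lemma \ref{push}, $T(X_2)\cap Y_2=\emptyset$. Therefore, for each $x$, either $x$
or $T(x)$ has only one partner. Since $\spt\gamma$ projects onto $X$ and onto $Y$,
it contains $(x,T(x))$.
\end{proof}

\section{Staying away from degenerate pairs: Proof of Theorem \ref{away}}

\paragraph{Strategy of the proof}
Suppose that $\Gamma$ contains a degenerate pair. Up to third order, the cost near
this pair is invariant under a simultaneous translation of the two points. A
competitor made of three points shows that the contact set cannot be nearly
invariant under this translation. On the other hand, continuous densities are
nearly invariant under it.

Comparing the potentials with their translates, we deduce that the mass of small
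neighbourhoods of the pair decays faster than the H\"older estimate allows. The
comparison uses a monotone function of the difference of two potentials, as in
\cite{JKT}. It may be seen as a finite difference relative of the five gradients
inequality of \cite{DMSV}.

\subsection{Normal form of the cost}

Translate $X$ and $Y$ so that the degenerate pair is $(0,0)$. Rotate so that
$N_X(0)=e_1$ and $N_Y(0)=e_2$. Near the origin, the points of $X$ and $Y$ are
\[
x=(-F(z),\,s,\,\xi),\qquad y=(-t,\,-G(w),\,\eta),
\]
where $z=(s,\xi)$ and $w=(t,\eta)$ lie in $\R\times\R^{n-1}$. The functions $F,G$
vanish at $0$ with their gradients, and their Hessians there are positive definite.

Every substitution $(x,y)\mapsto(Lx,L^{-\top}y)$ with $L$ linear preserves the cost
and our hypotheses. Write $x=(x^1,x^2,x')$ and $y=(y^1,y^2,y')$. For a suitable
$\beta\in\R^{n-1}$, the substitution
\[
x^2\mapsto x^2+\beta\cdot x',\qquad y'\mapsto y'-y^2\beta
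\]
removes the mixed terms in $s,\xi$ from $D^2F(0)$. It leaves $D^2G(0)$ unchanged,
since $y^2=O(|w|^2)$. The symmetric substitution does the same for $G$. After
rescaling the first two coordinates, we obtain
\[
F=\tfrac12s^2+a(\xi)+\widetilde F(z),\qquad G=\tfrac12t^2+b(\eta)+\widetilde G(w).
\]
Here $a,b$ are positive definite quadratic forms, and $\widetilde F,\widetilde G$
are $C^2$ and vanish to second order at $0$.

Now $x\cdot y=\xi\cdot\eta+tF-sG$. Put $\sigma=s-t$ and
\begin{align*}
H&=\xi\cdot\eta-\tfrac16\sigma^3-\sigma\big(a(\xi)+b(\eta)\big),&
R&=t\widetilde F-s\widetilde G,\\
U&=u-\tfrac16s^3-s\,a(\xi),& V&=v+\tfrac16t^3+t\,b(\eta).
\end{align*}
Then
\[
D(z,w):=U(z)+V(w)-H(z,w)-R(z,w)=u(x)+v(y)-x\cdot y\ge0,
\]
and $D$ vanishes exactly on $\Gamma$. Moreover $|\nabla R|=o(|z|^2+|w|^2)$. We still
write $f,g$ for the densities in the coordinates $z,w$. They are continuous and
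positive.

Since $\lambda(0,0)=0$, estimate (\ref{eq:holder}) and its symmetric version apply
to $(0,0)$ and any other pair of $\Gamma$. Therefore
\begin{equation}\label{near}
|y|^{2n}\le C|x|\quad\text{and}\quad|x|^{2n}\le C|y|\qquad\text{on }\Gamma.
\end{equation}

\subsection{Comparison with the translated potentials}

Fix $\delta\in(0,1/100]$ and consider the positive definite quadratic form
\[
Q(z,w)=\tfrac12\sigma^2+a(\xi)+b(\eta)+\delta s^2.
\]
For $\eps>0$ write $z_\pm=(s\pm\eps,\xi)$ and $w_\pm=(t\pm\eps,\eta)$, and put
$\mathcal E=\delta(Q(z,w)+\eps^2)$. There is $r_1>0$, depending on $\delta$, such that
\begin{equation}\label{error}
|R(z',w')-R(z,w)|\le\eps\,\mathcal E/10
\end{equation}
whenever $|z|,|w|,\eps\le r_1$, $z'\in\{z_-,z,z_+\}$ and $w'\in\{w_-,w,w_+\}$. Define
\begin{align*}
\phi(z)&=\frac{U(z)-U(z_+)}\eps,&\psi(w)&=\frac{V(w_+)-V(w)}\eps,\\
D_\pm&=\frac{D(z_\pm,w_\pm)}\eps\ge0,&
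q_\pm&=\tfrac12\sigma^2\pm\tfrac12\sigma\eps+\tfrac16\eps^2+a(\xi)+b(\eta).
\end{align*}

\begin{lemma}\label{diff}
For $(z,w)\in\Gamma$ with $|z|,|w|,\eps\le r_1$, we have
\begin{gather}
\phi(z),\ \psi(w_-)\le q_++\mathcal E,\qquad
\phi(z_-),\ \psi(w)\ge q_--\mathcal E,\label{d1}\\
\psi(w)-\phi(z)\ge D_+-\mathcal E,\qquad
\phi(z_-)-\psi(w_-)\ge D_--\mathcal E,\label{d2}\\
D_++D_-\ge\eps^2-3\sigma\eps-\mathcal E.\label{d3}
\end{gather}
\end{lemma}

\begin{proof}
We use $D(z,w)=0$ and (\ref{error}) throughout. We have
\begin{align*}
H(z,w)-H(z_+,w)&=H(z,w)-H(z,w_-)=\eps q_+,\\
H(z_-,w)-H(z,w)&=H(z,w_+)-H(z,w)=\eps q_-.
\end{align*}
So (\ref{d1}) follows from $D\ge0$ at these four shifted pairs. The inequalities
(\ref{d2}) follow from $H(z_\pm,w_\pm)=H(z,w)$.

For (\ref{d3}), add the inequalities $D\ge0$ at $(z_+,w)$, $(z,w_-)$ and $(z_-,w_+)$.
Their sum contains the same six values of $U$ and $V$ as
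$D(z_+,w_+)+D(z,w)+D(z_-,w_-)$. Hence
\begin{align*}
\eps(D_++D_-)
&\ge-\tfrac16\big[2(\sigma+\eps)^3+(\sigma-2\eps)^3-3\sigma^3\big]-\eps\mathcal E\\
&=\eps^3-3\sigma\eps^2-\eps\mathcal E.\qedhere
\end{align*}
\end{proof}

\subsection{Decay of the mass}

Let
\[
E(r)=\{(z,w)\in\Gamma:\ |z|,|w|\le r_1,\ Q(z,w)\le r^2\},\qquad M(r)=\gamma(E(r)).
\]

\begin{prop}\label{decay}
There is an absolute constant $C_0$ such that, for each fixed $\delta$ and all
sufficiently small $\eps$,
\[
M(\eps/10)\le C_0\sqrt\delta\;M(3\eps).
\]
\end{prop}

\begin{proof}
In this proof $C$ denotes absolute constants. By (\ref{near}), there is
$r_2<r_1/2$ such that every pair of $\Gamma$ with $|z|\le2r_2$ or $|w|\le2r_2$
satisfies $|z|,|w|\le r_1$. For $|z|,|w|\le r_2$ set
\[
\Phi(z)=\big(\eps^2-\phi(z)-\delta s^2\big)_+,\qquad
\Psi(w)=\big(\eps^2-\psi(w)-\delta t^2\big)_+.
\]
Extend these functions, and their translates, by zero to $X$ and $Y$. We take
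$\eps$ so small that $z,z_-,w,w_-$ belong to $B_{r_2}$ for all $(z,w)\in E(3\eps)$.
We estimate the integral against $\gamma$ of $I_++I_-$, where
\[
I_+=\Phi(z)-\Psi(w),\qquad I_-=\Psi(w_-)-\Phi(z_-).
\]

\emph{Step 1: localization.}
We have $q_-=\frac12(\sigma-\eps/2)^2+\eps^2/24+a+b\ge0$. Since $\delta\le1/100$,
\[
Q\le3(q_-+\delta\theta^2)+\eps^2\qquad\text{for }\theta=t\text{ and for }\theta=s-\eps.
\]
Let $(z,w)\in\Gamma$, and suppose that $\Psi(w)>0$ or $\Phi(z_-)>0$. Then (\ref{d1})
gives $q_-+\delta\theta^2\le\eps^2+\mathcal E$ for one of these values of $\theta$.
Thus $Q\le4\eps^2+3\delta(Q+\eps^2)$, so that $(z,w)\in E(3\eps)$.

On $E(3\eps)$ we have $\mathcal E\le10\delta\eps^2$. Using (\ref{d1}) again, we find
\begin{equation}\label{supp}
\Psi(w),\ \Phi(z_-)\le2\eps^2\,\mathbf 1_{E(3\eps)}(z,w)\qquad\text{on }\Gamma.
\end{equation}

\emph{Step 2: upper bound.}
The marginal constraints give
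\begin{align*}
\int(I_++I_-)\,d\gamma
={}&\int\Phi(z_-)\big(f(z_-)-f(z)\big)\,dz\\
&+\int\Psi(w)\big(g(w_+)-g(w)\big)\,dw.
\end{align*}
The densities are continuous and positive. So, as $\eps\to0$, (\ref{supp}) implies
\begin{equation}\label{upper}
\int(I_++I_-)\,d\gamma\le o(1)\int\big(\Phi(z_-)+\Psi(w)\big)\,d\gamma
\le o(1)\,\eps^2M(3\eps).
\end{equation}

\emph{Step 3: lower bound.}
On $\Gamma\setminus E(3\eps)$, we have $I_\pm\ge0$ by (\ref{supp}). On $E(3\eps)$, we
have $|\sigma|\le5\eps$ and $|s|\le3\eps/\sqrt\delta$. Hence the four numbers
\[
\delta s^2,\quad\delta t^2,\quad\delta(s-\eps)^2,\quad\delta(t-\eps)^2
\]
differ by at most $C\sqrt\delta\,\eps^2$.

If $\Psi(w)=0$, then $I_+=\Phi(z)$. If $\Psi(w)>0$, then (\ref{d2}) gives
$I_+\ge D_+-C\sqrt\delta\,\eps^2$. The same reasoning applies to $I_-$. So on $E(3\eps)$,
\begin{equation}\label{both}
I_++I_-\ge\min\{\Phi(z),D_+\}+\min\{\Psi(w_-),D_-\}-C\sqrt\delta\,\eps^2.
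\end{equation}
Both minima are nonnegative.

On the smaller set $E(\eps/10)$, we have $|\sigma|\le\eps/6$ and
\[
q_++\delta s^2=Q+\tfrac12\sigma\eps+\tfrac16\eps^2\le\eps^2/2.
\]
By (\ref{d1}) and (\ref{d3}), each of $\Phi(z)$, $\Psi(w_-)$ and $D_++D_-$ is then at
least $\eps^2/2-C\sqrt\delta\,\eps^2$. The same bound therefore holds for the sum of
the two minima in (\ref{both}). Integrating, we obtain
\[
\int(I_++I_-)\,d\gamma\ge\tfrac12\eps^2M(\eps/10)-C\sqrt\delta\,\eps^2M(3\eps).
\]
Together with (\ref{upper}), this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{away}]
Choose $\delta$ with $C_0\sqrt\delta<30^{-2n^2}$. For a fixed small $r$, Proposition
\ref{decay} gives
\[
M(30^{-j}r)\le(C_0\sqrt\delta)^j\qquad\text{for all }j\ge1.
\]
By (\ref{near}), however, $E(\rho)$ contains every pair of $\Gamma$ with
$|z|\le\rho^{2n}/C$, for small $\rho$. Hence $M(\rho)\ge\rho^{2n^2}/C$. These two
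bounds contradict each other for large $j$. So $\lambda$ does not vanish on the
compact set $\Gamma$.

The dependence of $\lambda_0$ follows by compactness. Take a sequence of densities
with common bounds and moduli of continuity. Along a subsequence, the densities and
the normalized potentials converge uniformly, and the plans converge weakly. Contact
pairs with $\lambda\to0$ would then produce a degenerate contact pair for the limit
problem.
\end{proof}

\section{Proof of Theorem \ref{lip}}

Constants may now depend on all the data.

\subsection{Estimates where mass may split}

The following proposition needs only the hypotheses of Theorem \ref{away}.

\begin{prop}\label{contact}
The map $T^-$ is bi-Lipschitz. Moreover, for $x_0\in X_2\cup T^{-1}(Y_2)$ and $x\in X$,
\begin{equation}\label{bilip}
C^{-1}|x-x_0|\le|T(x)-T(x_0)|\le C|x-x_0|.
\end{equation}
\end{prop}

\begin{proof}
By Theorem \ref{away}, $\Gamma^+$ and $\Gamma^-$ are at positive distance. So two
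pairs on different branches satisfy $d+\ell\ge1/C$, and Proposition \ref{tube} gives
$k\le Cd$.

Let $x_0\in X_2$ and $(x_1,y_1)\in\Gamma$. The number $k$ is the same for the two
partners of $x_0$. Using the partner on the branch opposite to $(x_1,y_1)$, we get
$k\le Cd$. Now let $y_0$ be the partner on the same branch as $(x_1,y_1)$. Lemma
\ref{trans}, with $m=\lambda_0$, gives $|y_1-y_0|\le Cd$. This proves that $T^-$ is
Lipschitz, and gives the upper bound in (\ref{bilip}) for $x_0\in X_2$.

For the lower bound, write $T(x_0)=T^-(x_0)+\tau N_X(x_0)$, where $\tau\ge1/C$. The
monotonicity of $\Gamma$ gives $(T(x)-T^-(x_0))\cdot(x-x_0)\ge0$. Hence
\[
(T(x)-T(x_0))\cdot(x-x_0)\ge\tau N_X(x_0)\cdot(x_0-x)\ge|x-x_0|^2/C.
\]
The remaining assertions follow by exchanging $X$ and $Y$.
\end{proof}

\subsection{Regularity outside $\Sigma$}

For a Borel set $E\subset X\setminus\Sigma$, the mass leaving $E$ and the mass
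reaching $T(E)$ both travel along $\Gamma^+$. So $\mu(E)=\nu(T(E))$. Since $T$ is
bi-Lipschitz on $\Sigma$, it follows that
\begin{equation}\label{vol}
C^{-1}\Hn(E)\le\Hn(T(E))\le C\,\Hn(E)\qquad\text{for all Borel }E\subset X.
\end{equation}

Let $x\notin\Sigma$, let $O'$ be a small coordinate ball about $T(x)$, and put
$O=T^{-1}(O')$. Then $T$ is optimal between $\mu|_O$ and $\nu|_{O'}$. By Theorem
\ref{away}, $\lambda(x,T(x))>0$, so Proposition \ref{curv} applies near this pair.
The maps $D_xc(x',\cdot)$, for $x'$ near $x$, are diffeomorphisms near $T(x)$ with
uniform bounds. They therefore send sufficiently small balls to convex sets.
Theorem \ref{local} and its symmetric version prove point 2.

If $\Sigma=\emptyset$, then $T$ induces $\gamma$. If $\Sigma\ne\emptyset$, then
$\gamma(\Gamma^-)>0$, because $\Gamma^-$ is open in $\Gamma$. For every Borel set
$E\subset X_2$, the image $T(E)$ misses $Y_2$. So the outer branch over $E$ carries
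the mass $\nu(T(E))\ge\mu(E)/C$. Thus both branches carry mass over a set of positive
measure, and $\gamma$ is not induced by a map. This proves point 3.

\subsection{The global Lipschitz bound}

\begin{prop}\label{bounded}
The differential $DT$ is bounded on $X\setminus\Sigma$.
\end{prop}

\begin{proof}
Otherwise there are points $x_j\notin\Sigma$ with $|DT(x_j)|\to\infty$. By point 2,
we may assume that $x_j\to\bar x\in\Sigma$. Choose charts near $\bar x$ and
$T(\bar x)$ in which $\beta(z,w)=x(z)\cdot y(w)$ has mixed Hessian equal to the
identity at this pair. In these charts, let $z_j\in\Sigma$ be a point nearest to
$x_j$, let $r_j=|x_j-z_j|$, and let $w_j=T(z_j)$. Define
\[
T_j(z)=\frac{T(z_j+r_jz)-w_j}{r_j}.
\]
Rescale $\beta,u,v$ in the same variables and divide them by $r_j^2$. Subtract
functions of $z$ alone and of $w$ alone, so that the rescaled cost $\beta_j$ vanishes
when $z=0$ or $w=0$. We obtain
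\[
U_j(z)+V_j(w)\ge\beta_j(z,w),\quad\text{with equality when }w=T_j(z),
\]
where $U_j(0)=V_j(0)=0$, and $\beta_j\to z\cdot w$ smoothly on compact sets.

By (\ref{bilip}), $|z|/C\le|T_j(z)|\le C|z|$ on balls that exhaust $\R^n$. Hence
$U_j,V_j$ are locally uniformly Lipschitz. Along a subsequence they converge to finite
convex functions $U,V$, conjugate to each other. In particular $U$ is superlinear.

The measures $(\mathrm{id},T_j)_\#dz$ converge locally, along a further subsequence,
to a measure on the graph of $\partial U$. By (\ref{vol}), its marginals are $dz$ and
$\rho\,dw$, with $1/C\le\rho\le C$. As $V$ is differentiable almost everywhere,
\[
\int_{\partial U(E)}\rho\,dw=|E|\qquad\text{for every Borel set }E.
\]
By Theorem \ref{caff}, $U$ is strictly convex and $C^1$. Consequently
$T_j\to\nabla U$ locally uniformly, and the same holds for the inverse maps.

We may assume that $(x_j-z_j)/r_j\to z_*$. Every compact subset of $z_*+B_1$ avoids
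the rescaled set $\Sigma$ for large $j$. On such a subset, the Jacobians of $T_j$
converge uniformly to the constant $\kappa=f(\bar x)/g(T(\bar x))$, where the
densities are read in the charts. Thus $\det D^2U=\kappa$ in $z_*+B_1$, and $U$ is
smooth there.

Let $A=D^2U(z_*)$. For a small fixed $\theta>0$, use the variables
\[
\hat z=\theta^{-1}A^{1/2}(z-z_*),\qquad
\hat w=\theta^{-1}A^{-1/2}\big(w-\nabla U(z_*)\big).
\]
In these variables, $\nabla U$ differs from the identity by $O(\theta)$ on $B_2$. The
costs, divided by $\theta^2$, converge smoothly to $\hat z\cdot\hat w$, up to
functions of one variable. The source and target densities converge in
$C^{0,\alpha}$ to the same constant, because $\det A=\kappa$.

Choose first $\theta$ small and then $j$ large. Theorem \ref{epsreg} bounds $DT_j$,
uniformly in $j$, on a fixed neighbourhood of $z_*$. This contradicts
$|DT(x_j)|\to\infty$.
\end{proof}

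By Propositions \ref{contact} and \ref{bounded}, the pointwise Lipschitz constant of
$T$ is bounded on $X$. Hence $T$ is Lipschitz, and by symmetry so is $T^{-1}$.
Finally,
\[
T(x)\cdot(x'-x)\le u(x')-u(x)\le T(x')\cdot(x'-x).
\]
So the gradient of $u$ along $X$ is $P_xT(x)$, which is Lipschitz. The same argument
applies to $v$, and Theorem \ref{lip} is proved. \qed

\section{Proof of Theorem \ref{sharp}}

Translations do not affect optimality. We therefore take $Y=\mathbb S^n$ and
$X=2e_1+\mathbb S^n$. All objects below are invariant under the orthogonal
transformations fixing $e_1$.

\paragraph{A smooth contact set with two branches}
Let $Y'\subset Y$ be a small closed cap about $e_1$. Let $\chi_0\ge0$ be a smooth
function on $Y$ vanishing exactly on $Y'$. For small $\kappa>0$,
\[
h(x)=|x|\big(1-\kappa\chi_0(x/|x|)\big)
\]
is the support function of a convex body contained in the closed unit ball, and
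$D^2h(x)$ is positive definite on $x^\perp$. We have $|\nabla h(x)|\le1$. Equality
holds exactly when $x/|x|\in Y'$, and then $\nabla h(x)=x/|x|$. The cone over $Y'$
meets $X$ transversally in two disjoint caps. Let $X'$ be the one nearer the origin.

Put $u_0=h|_X$ and $v_0(y)=\max_{x\in X}\{x\cdot y-u_0(x)\}$, and let
$D_0=u_0+v_0-x\cdot y$. We claim that $D_0(x,y)=0$ exactly when
\[
y=\nabla h(x)+\tau N_X(x),\qquad\tau\ge0.
\]
Convexity shows that this condition is sufficient. Conversely, the first order
condition gives this form with $\tau\in\R$. Negative values are impossible, because
$h$ is linear on the ray through $x$, and that ray either meets $X$ again or is
tangent to it.

The contact set is thus the union of two graphs. One is that of the exit point
$T_0(x)$ of the above half-line. The other is that of $T_0^-(x)=x/|x|$ over $X'$.
No contact pair is degenerate, so $T_0$ is smooth. The Hessian of
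$D_0(\cdot,T_0(x))$ at $x$ is $D^2h|_{T_xX}+\tau\,\mathrm{II}_x$, which is positive
definite. So $T_0$ is a local diffeomorphism.

It is also injective. Indeed, if $\tau>0$, then $x$ is the only partner of $T_0(x)$.
If $\tau=0$, then $x$ is the point of the far cap on the ray through $T_0(x)$. Hence
$T_0$ is a diffeomorphism. We denote its Jacobian by $f_0$. Note that $T_0(X')$ and
$Y'$ are disjoint.

\paragraph{Perturbation}
Any function $\tilde u$ close to $u_0$ in $C^{1,1}$ determines a bi-Lipschitz map
$\tilde T$ close to $T_0$, and a function $\tilde v$, through
\[
P_x\tilde T(x)=\nabla_X\tilde u(x),\qquad
\tilde u(x)+\tilde v(\tilde T(x))=x\cdot\tilde T(x).
\]
This correspondence is local, and symmetric in $\tilde u$ and $\tilde v$.

Fix a closed concentric cap $X''$ in the interior of $X'$. Let $Y''=T_0^-(X'')$, and
let $J>0$ be the Jacobian of $(T_0^-)^{-1}$ on $Y'$. For small $\eps>0$ we make two
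modifications.
\begin{itemize}
\item We keep $u_0$ on $X''$. On a thin collar outside $X''$, we continue it in a
$C^1$ way so that $\operatorname{Jac}\tilde T=f_0+\eps$.
\item We keep $v_0$ on $Y''$. On a thin collar outside $Y''$, we continue it in a
$C^1$ way so that $\tilde S=\tilde T^{-1}$ satisfies
$f_0(\tilde S)\operatorname{Jac}\tilde S=1+\eps J$.
\end{itemize}
Each condition is a nonsingular ordinary differential equation in the polar angle.
On a collar of fixed width, its solution is smooth and differs from the old potential
by $O(\eps)$ in $C^2$. The images of concentric caps are enlarged. So the outward
derivative of the potential increases, and the difference is nonnegative.

We multiply each difference by a smooth nonnegative cutoff, equal to $1$ near $X''$
or $Y''$ and supported in the interior of $X'$ or $Y'$. The two modifications do not
interact, since $T_0(X')\cap Y'=\emptyset$.

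For small $\eps$, the function $\tilde D=\tilde u+\tilde v-x\cdot y$ is nonnegative.
Near the graph of $T_0$, this follows from its uniform convexity in $x$. Near the
graph of $T_0^-$, it follows from $\tilde u\ge u_0$ and $\tilde v\ge v_0$. Elsewhere
$D_0$ is bounded below by a positive constant. Moreover, $\tilde D$ vanishes on the
graph of $\tilde T$, and on the graph of $T_0^-$ over $X''$.

\paragraph{The densities}
Let $\chi\ge0$ be smooth, supported in the interior of $Y'$, and equal to $1$ near
$Y''$. Let $\gamma$ be the sum of two measures:
\begin{itemize}
\item the measure on the graph of $\tilde T$ whose second marginal has density
$1+\eps J\chi\mathbf 1_{Y\setminus Y''}$;
\item the measure on the graph of $T_0^-$ whose first marginal has density
$\eps\mathbf 1_{X''}$.
\end{itemize}
Since $\gamma$ is concentrated on $\{\tilde D=0\}$, it is optimal. Its second marginal
has the smooth density $1+\eps J\chi$. Its first marginal has density $f_0+\eps$ near
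$X''$ and density $f_0$ near $T_0^{-1}(Y'')$. Elsewhere this density is smooth and
positive by construction.

After normalizing the total mass, we have positive $C^\infty$ densities whose outer
map is $\tilde T$. Its Jacobian jumps by $\eps$ across $\partial X''$, so it is not
$C^1$. \qed

\end{document}
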